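\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\fl}{\operatorname{fl}}
\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\Filt}{\operatorname{Filt}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Mut}{\operatorname{Mut}}
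\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\dep}{\operatorname{dep}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}

\title{Bricks, length hearts and stability conditions for 3-fold flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{extended heart, Happel-Reiten-Smal{\o} tilting, flop, spherical object, stability condition}

\begin{document}

\begin{abstract}
For a 3-fold flopping contraction with Gorenstein terminal singularities, we classify the brick complexes, in particular the spherical objects, and the length hearts in the derived category of complexes supported on the exceptional fibre. We deduce that the space of Bridgeland stability conditions on this category is connected. The proof shortens the extended heart containing an object, by Happel-Reiten-Smal{\o} tilts performed along one part of the fibre at a time.
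\end{abstract}

\maketitle

\section*{Introduction}

Flops of 3-folds induce derived equivalences \cite{B1,C,V}, and these equivalences are governed by tilting theory \cite{IW1,W}. Let $f\colon X\to\Spec R$ be a 3-fold flopping contraction, where $R$ is complete local and $X$ has Gorenstein terminal singularities. Let $C$ be the reduced exceptional fibre. Two triangulated categories are attached to $f$: the category $\cD$ of complexes supported on $C$, and its subcategory $\mathcal{C}$ of complexes annihilated by $Rf_*$. The first is controlled by an affine hyperplane arrangement and the second by a finite one \cite{IW2}. Following work of Toda \cite{T}, Hirano and Wemyss \cite{HiW} described a distinguished component of the stability manifold of each as a covering of the complement of a complexified arrangement. See also \cite{HH}.

For $\mathcal{C}$, Hara and Wemyss \cite{HaW} classified the spherical objects and the bounded $t$-structures, and proved that the stability manifold has no other component. Their argument relies on finiteness, and the corresponding problems for $\cD$ have, to our knowledge, remained open. Keating and Smith \cite{KS} classified the spherical objects for the Atiyah flop. For a general flop, Shimpi \cite{S} classified the hearts lying within one tilt of the perverse heart, and the bricks in the perverse heart. For surfaces of type $A$, the analogous problems were solved in \cite{IU,IUU}. Connectedness cannot be taken for granted in dimension three, since it fails for a very general quintic \cite{N}, see also \cite{OY}.

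In this paper, we solve these problems for spherical objects, length hearts and stability conditions, with no restriction on the number or the lengths of the flopping curves. A \emph{model} is a scheme obtained from $X$ by iterated flops. The models are related by \emph{flop equivalences}, and the images of their tilting hearts under these equivalences are the \emph{standard hearts} of $\cD$, see \Cref{def:standard}. An object $E$ is a \emph{brick complex} if $\End(E)=\mathbb{C}$ and $\Hom(E,E[j])=0$ for $j<0$. Every spherical object is a brick complex.

\begin{theorem}[\Cref{thm:brick}]
Up to shift, the brick complexes in $\cD$ are the simple objects of the standard hearts, and the images under flop equivalences of the skyscraper sheaves on the models.
\end{theorem}

\begin{theorem}[\Cref{thm:heart}]
Up to shift, every length heart in $\cD$ is standard. In particular, up to shift, any two length hearts are connected by a finite sequence of simple tilts.
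\end{theorem}

When $C$ is reducible, there are also hearts that are not within one tilt of any length heart, see \Cref{ex:drift}. They do not occur as hearts of generic rotations of stability conditions, and we obtain the following.

\begin{theorem}[\Cref{thm:stab}]
The space $\Stab\cD$ of locally finite stability conditions on $\cD$ is connected.
\end{theorem}

Thus the description in \cite{HiW} applies to the whole stability manifold.

We use the language of Zhou \cite{Z}: a heart at finite distance from a given heart $\cB$ lies in an extended heart $\cB[m-1]*\cdots*\cB$, and is studied by Happel-Reiten-Smal{\o} tilting there. We try to make $m$ as small as possible. Shortening by simple tilts is the strategy of \cite{HaW}. In $\cD$ it need not terminate, because the highest and the lowest cohomology of an object may be supported on distant parts of $C$. We overcome this in two steps. First, we define extended hearts \emph{relative} to the subcategory of complexes supported on one component of the support of the highest cohomology. Second, we show that a sequence of tilts which does not terminate determines a divisor class. On a model where this class is nef along that component, the support of the highest cohomology has lost a curve. The use of supports is in the spirit of \cite{IU}, and limits of alcoves also appear in \cite{S}.

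In \Cref{sec:ext}, we introduce relative extended hearts. In \Cref{sec:flop}, we construct the standard hearts and their restrictions to a part of the fibre. The reduction theorem is proved in \Cref{sec:short}, and the three theorems above are deduced from it in \Cref{sec:class}. In \Cref{sec:app}, we derive the facts on tilting bundles that we need from the mutation theory of Iyama and Wemyss.

\subsection*{Convention}

We work over $\mathbb{C}$. Subcategories are full, and points of schemes are closed unless called generic. A \emph{heart} is the heart of a bounded $t$-structure, and it is a \emph{length heart} if all of its objects have finite length. If two hearts in the same category are contained one in the other, they are equal. We write $\mathcal{X}*\mathcal{Y}$ for the subcategory of objects $E$ admitting a triangle $A\to E\to B\to A[1]$ with $A\in\mathcal{X}$ and $B\in\mathcal{Y}$. A real function on a Grothendieck group is \emph{positive on} a heart if it is positive on each of its nonzero objects. For an algebra $\Gamma$, we write $\fl\Gamma$ for the category of modules of finite length.

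\section{Extended hearts relative to a subcategory}\label{sec:ext}

Let $\cD$ be a triangulated category, $\cD'$ a triangulated subcategory, and $\cB$ a heart in $\cD'$. The \emph{$m$-extended heart} of $\cB$ is $\cB[m-1]*\cdots*\cB$. The hearts contained in the $(m+1)$-extended heart correspond to the $s$-torsion pairs in the $m$-extended heart, see \cite{AET} and \cite[Section~1]{Z}. For $m=1$, they are the subcategories $\cF[1]*\cT$ with $(\cT,\cF)$ a torsion pair in $\cB$ \cite{HRS}. We call these the \emph{tilts} of $\cB$. Since $(\cF[1],\cT)$ is a torsion pair in the tilt, a simple object of the tilt belongs to $\cF[1]$ or to $\cT$.

For a simple object $S$ of a length heart $\cH$, the \emph{simple tilt} at $S$ is
$$\mu_S\cH=(\Filt S)[1]*\{A\in\cH\mid\Hom(A,S)=0\},$$
where $\Filt S$ is the extension closure of $S$.

\begin{definition}
For any $E\in\cD$, not necessarily in $\cD'$, we set
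\begin{align*}
\tp_\cB E&=\sup\{j\mid\Hom(E,A[-j])\neq0\text{ for some }A\in\cB\},\\
\dep_\cB E&=\inf\{j\mid\Hom(A[-j],E)\neq0\text{ for some }A\in\cB\}.
\end{align*}
\end{definition}

If $E\in\cD'$ and $b\leq t$, then the inequalities $\dep_\cB E\geq b$ and $\tp_\cB E\leq t$ say that $E[t]$ belongs to the $(t-b+1)$-extended heart of $\cB$. For general $E$, we regard them as membership in an extended heart relative to $\cD'$.

\begin{lemma}\label{lem:unique}
Let $\cH$ and $\cH'$ be tilts of $\cB$, and $\theta\colon K_0(\cD')\to\mathbb{R}$ a homomorphism. If $\theta$ is positive on $\cH$ and non-negative on $\cH'$, then $\cH=\cH'$.
\end{lemma}

\begin{proof}
Let $(\cT,\cF)$ and $(\cT',\cF')$ be the torsion pairs. The signs of $\theta$ give $\cT\cap\cF'=0=\cT'\cap\cF$. The $\cF'$-quotient of an object of $\cT$ lies in $\cT\cap\cF'$, so $\cT\subseteq\cT'$. In the same way, $\cT'\subseteq\cT$.
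\end{proof}

\begin{lemma}\label{lem:step}
Let $E\in\cD$ satisfy $\dep_\cB E\geq b$, and let $\cH=\cF[1]*\cT$ be a tilt of $\cB$. Then $\dep_\cH E\geq b$. Suppose moreover that $\cH$ is a length heart with $\tp_\cH E\leq t$, and that $S\in\cH$ is a simple object with
$$\Hom(S[-b],E)\neq0\quad\text{and}\quad\Hom(E,S[-t])=0.$$
Then $\mu_S\cH$ is a tilt of $\cB$ whose torsion-free class strictly contains $\cF$, and $\tp_{\mu_S\cH}E\leq t$.
\end{lemma}

\begin{proof}
The first assertion follows from $\cH\subseteq\cB[1]*\cB$. Since $\Hom(\cB[1-b],E)=0$, the object $S$ is not in $\cF[1]$, so $S\in\cT$. Hence $\mu_S\cH\subseteq\cB[1]*\cB$. As $\Hom(\cF[1],S)=0$, the heart $\mu_S\cH$ contains $\cF[1]$, and it also contains $S[1]$. Finally, $\mu_S\cH$ is built by extensions from $S[1]$ and objects of $\cH$, and $\Hom(E,S[1-j])=0$ for all $j>t$.
\end{proof}

The next lemma will supply the vanishing required in \Cref{lem:step}. Let $(O,\mathfrak{n})$ be a complete noetherian local ring and $\Gamma$ a module-finite $O$-algebra. We regard $\cL=\fl\Gamma$ as a heart in the subcategory of $D^b(\mod\Gamma)$ of complexes with cohomology of finite length.

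\begin{lemma}\label{lem:corner}
Let $0\neq P\in D^b(\mod\Gamma)$ have cohomology of dimension at most one over $O$. Let $\beta$ and $t$ be the lowest and the highest degree of its cohomology, and put $b=\dep_\cL P$.
\begin{enumerate}
\item[(a)] We have $\tp_\cL P=t$ and $\beta\leq b\leq\beta+1$. Moreover, $\Hom(P,A[-t])\cong\Hom(H^t(P),A)$ for $A\in\cL$.
\item[(b)] Suppose that $H^t(P)$ has finite length. Then $b\leq t$. If $S\in\cL$ is simple and $u\colon P\to S[-t]$ and $v\colon S[-b]\to P$ are nonzero, then
$$v[b-t]\circ u\colon P\to P[b-t]$$
is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements about $t$ in (a) follow by truncation, because $H^t(P)$ has a simple quotient. For $A\in\cL$, we have $\Hom(A,P[j])=\Hom(A,R\Gamma_{\mathfrak{n}}P[j])$, and a nonzero $\mathfrak{n}$-torsion module has a nonzero socle. So $b$ is the least $j$ with $H^j_{\mathfrak{n}}(P)\neq0$. By the assumption on dimensions, there are exact sequences
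$$0\to H^1_{\mathfrak{n}}(H^{j-1}(P))\to H^j_{\mathfrak{n}}(P)\to H^0_{\mathfrak{n}}(H^j(P))\to0.$$
One of $H^0_{\mathfrak{n}}(H^\beta(P))$ and $H^1_{\mathfrak{n}}(H^\beta(P))$ is nonzero, which gives $\beta\leq b\leq\beta+1$. The same sequences give $b\leq t$ in (b).

Write $u=\pi[-t]\circ q$, where $q\colon P\to H^t(P)[-t]$ is the truncation and $\pi\colon H^t(P)\to S$ is surjective. Since $\ker\pi\in\cL$, we have $\Hom((\ker\pi)[1-b],P)=0$. Hence
$$w=v[b-t]\circ\pi[-t]\colon H^t(P)[-t]\to P[b-t]$$
is nonzero. If $w\circ q=0$, then $w$ factors through the cone of $q$, whose cohomology lies in degrees $\leq t-2$. But the cohomology of $P[b-t]$ lies in degrees $\geq\beta-b+t\geq t-1$. So $w=0$, a contradiction.
\end{proof}

\section{Standard hearts of a flopping contraction}\label{sec:flop}

From now on, $f\colon X\to\Spec R$ is a flopping contraction as in the introduction, and $C=C_1\cup\cdots\cup C_n$ with $n\geq1$. By a \emph{curve} we mean one of the $C_i$. For a closed subset $Z\subseteq C$, let $\cG_Z\subseteq\coh X$ and $\cD_Z\subseteq D^b(\coh X)$ consist of the objects supported on $Z$. We write $\cG(X)=\cG_C$ and $\cD=\cD(X)=\cD_C$. A \emph{model} is a scheme over $\Spec R$ obtained from $X$ by finitely many flops of curves, and we use the same notation for it.

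Let $L=L_0\oplus\cdots\oplus L_n$ be a reflexive $R$-module with pairwise non-isomorphic indecomposable summands. Its \emph{mutation} $\nu_iL$ is obtained by replacing $L_i$ with the kernel of a minimal right $\add(L/L_i)$-approximation of $L_i$. We write $(-)^*=\Hom_R(-,R)$. The following known results are all that we use about flops.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item[(a)] \textup{(\cite{V})} Each $C_i$ is isomorphic to $\mathbb{P}^1$, and the degrees on the $C_i$ identify $\Pic X$ with $\mathbb{Z}^n$. Line bundles of non-negative degrees are globally generated. There is a distinguished tilting bundle on $X$ with $n+1$ indecomposable summands. We denote its direct image by $N_X$.
\item[(b)] \textup{(\cite{K,W,HiW})} There are finitely many models. Each is a flopping contraction with Gorenstein terminal singularities and with $n$ curves. Their Picard groups coincide inside the class group of $R$, and their nef cones cover $W=\Pic X\otimes\mathbb{R}$.
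\item[(c)] \textup{(\cite{W,IW1,IW2,HiW})} The modules $N_{X'}$, for all models $X'$, belong to a single mutation class $\Mut$. For $L\in\Mut$, we have $\nu_i\nu_iL\cong L$ and $\nu_iL\cong(\nu_i(L^*))^*$.
\item[(d)] \textup{(\cite{IW2,HiW})} There is a finite set $\Delta$ of nonzero elements of $N_1=\Hom(\Pic X,\mathbb{Z})$ with the following property. The open simplices in $W$ with vertices $\det L_i/\rk L_i$, for $L\in\Mut$, are exactly the components of the complement of the hyperplanes
$$\{\xi\in W\mid\xi\cdot\alpha=m\},\quad\alpha\in\Delta,\ m\in\mathbb{Z}.$$
The mutation $\nu_i$ crosses the wall opposite to the $i$-th vertex.
\end{enumerate}
\end{theorem}

In \cite{IW2,HiW}, statement (d) is formulated for cones in the Grothendieck group of projective $\End_R(N_X)$-modules. Rank and determinant identify that group with $\mathbb{Z}\oplus\Pic X$. We call the simplex in (d) the \emph{alcove} of $L$.

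An object $A\in\cD$ has an Euler characteristic $\chi(A)$ and a curve class $[A]\in N_1$. By d\'evissage, these identify $K_0(\cD)$ with $\mathbb{Z}\oplus N_1$. All skyscraper sheaves $\cO_x$ have the class $\delta=(1,0)$. For $\xi\in W$, we set
$$\theta_\xi(A)=\chi(A)-\xi\cdot[A].$$
For a vector bundle $\cV$ of rank $r$, we then have $\chi(\cV,A)=r\,\theta_{\det\cV/r}(A)$.

The following proposition is proved in \Cref{sec:app}.

\begin{proposition}\label{prop:bundle}
Let $X'$ be a model and $L\in\Mut$.
\begin{enumerate}
\item[(a)] There is a tilting bundle $\cV_L$ on $X'$ with direct image $L$. The subcategory
$$\cH_L(X')=\{A\in\cD(X')\mid\Hom(\cV_L,A[j])=0\text{ for }j\neq0\}\simeq\fl\End_R(L)$$
is a tilt of $\cG(X')$ containing all skyscraper sheaves. The function $\theta_\xi$ is positive on it if and only if $\xi$ lies in the alcove of $L$.
\item[(b)] If the simple object $S_i\in\cH_L(X')$ corresponding to $L_i$ is a sheaf, then $\cH_{\nu_iL}(X')=\mu_{S_i}\cH_L(X')$.
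\end{enumerate}
\end{proposition}

For two models $X'$ and $X''$, the tilting bundles with direct image $L$ give an equivalence
$$\Psi_L\colon D^b(\coh X')\xrightarrow{\ \sim\ }D^b(\mod\End_R(L))\xrightarrow{\ \sim\ }D^b(\coh X'').$$
It maps $\cD(X')$ onto $\cD(X'')$ and $\cH_L(X')$ onto $\cH_L(X'')$. It preserves $\theta_\xi$ for each vertex $\xi$ of the alcove of $L$, and hence it preserves $\chi$ and the curve class.

\begin{definition}\label{def:standard}
A \emph{flop equivalence} is a finite composition of equivalences $\Psi_L$. A \emph{standard heart} of $\cD$ is a heart $\Phi(\cH_L(X'))$, where $\Phi\colon\cD(X')\to\cD$ is a flop equivalence.
\end{definition}

\begin{remark}\label{rmk:connected}
Any two standard hearts are connected by simple tilts, taken in either direction. Indeed, the simple objects of $\cH_L(X')$ and $\cH_{\nu_iL}(X')$ attached to the common wall have opposite classes, with nonzero curve class. Each is a sheaf or a shifted sheaf, so one of them is a sheaf, and \Cref{prop:bundle}~(b) applies. Thus all the hearts $\cH_L(X')$ on one model are connected. Moreover, $\Psi_L$ identifies one such heart on $X'$ with one on $X''$.
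\end{remark}

For the rest of this section, let $Z\subseteq C$ be a connected union of $k\geq1$ curves. Choose a line bundle $\mathcal{N}$ of degree zero on the curves in $Z$ and of positive degree on the other curves. Its section ring defines a morphism $g\colon X\to Y$ to a normal scheme, which contracts $Z$ to a point $y$ and is an isomorphism elsewhere. We say that a model is \emph{over $Y$} if $\mathcal{N}$ is nef on it.

\begin{lemma}\label{lem:over}
\begin{enumerate}
\item[(a)] A model $X'$ over $Y$ admits a morphism to $Y$ which is an isomorphism over $Y\setminus\{y\}$. Its reduced fibre $Z'$ over $y$ is a connected union of $k$ curves.
\item[(b)] For any $\omega\in W$, there is a model $X'$ over $Y$ such that $\omega$ is non-negative on the curves in $Z'$.
\item[(c)] An equivalence $\Psi_L$ between models $X'$ and $X''$ over $Y$ fixes $\cO_x$ for each point $x\in Y\setminus\{y\}$, and maps $\cD_{Z'}$ onto $\cD_{Z''}$.
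\end{enumerate}
\end{lemma}

\begin{proof}
(a) The section ring of $\mathcal{N}$ is the same on $X'$ as on $X$, so we get a small morphism $X'\to Y$. An ample divisor on $X'$ is Cartier on $X$, hence on $Y\setminus\{y\}$. So over this open set it is a pullback, and the morphism is an isomorphism there. The fibre $Z'$ is connected since $Y$ is normal, and it has $k$ curves since both models have $n$ curves.

(b) By \Cref{thm:known}~(b), there is a model on which $\mathcal{N}+\varepsilon\omega$ is nef for all small $\varepsilon>0$. It has the required properties.

(c) The two tilting bundles agree over $Y\setminus\{y\}$, compatibly with the action of $\End_R(L)$. So they assign the same module to $\cO_x$. The subcategory $\cD_{Z'}$ consists of the objects of $\cD(X')$ having no nonzero morphisms to shifts of these $\cO_x$.
\end{proof}

Put $\cH_L^Z=\cH_L(X)\cap\cD_Z$. Since $\cG_Z$ is a Serre subcategory of $\cG(X)$, this is a heart in $\cD_Z$, and it is a tilt of $\cG_Z$.

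\begin{lemma}\label{lem:local}
There are a module-finite algebra $\Gamma$ over $O=\widehat{\cO}_{Y,y}$ and a triangle functor $E\mapsto P(E)$ from $\cD$ to $D^b(\mod\Gamma)$ with the following properties.
\begin{enumerate}
\item[(a)] It induces an equivalence $\cH_L^Z\simeq\fl\Gamma$, and it is bijective on $\Hom(A,E)$ and on $\Hom(E,A)$ for $A\in\cD_Z$ and $E\in\cD$.
\item[(b)] Each $H^j(P(E))$ has dimension at most one. It has finite length if the support of $H^j(E)$ contains no curve that meets $Z$ without lying in $Z$.
\end{enumerate}
The heart $\cH_L^Z$ has $k+1$ simple objects. Their classes are linearly independent in $K_0(\cD)$ and have nonzero curve class. Each of them is a composition factor of $\cO_x$ for $x\in Z$.
\end{lemma}

\begin{proof}
Let $\widehat{X}=X\times_Y\Spec O$, and denote pullback to $\widehat{X}$ by a hat. The sheaf $R^1g_*\mathcal{E}nd(\cV_L)$ is supported at $y$. It vanishes by the Leray spectral sequence, since $\Ext^1(\cV_L,\cV_L)=0$ and $H^2(Y,-)=0$. As $\widehat{X}\to X$ is flat and affine, $\widehat{\cV}_L$ is a tilting bundle. Put $\Gamma=\End(\widehat{\cV}_L)$ and $P(E)=\RHom(\widehat{\cV}_L,\widehat{E})$.

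For $A\in\cD_Z$, the complexes $Rg_*R\mathcal{H}om(A,E)$ and $Rg_*R\mathcal{H}om(E,A)$ have cohomology of finite length supported at $y$. The same holds with $\cV_L$ in place of $E$ in the second complex. So (a) follows by flat base change. On the punctured spectrum of $O$, the complex $P(E)$ is $\widehat{\cV}_L^\vee\otimes\widehat{E}$, which gives (b).

By d\'evissage, $K_0(\cD_Z)$ is the subgroup of $K_0(\cD)$ generated by $\delta$ and the classes of the $k$ curves in $Z$. The simple objects form a basis of it. Every indecomposable summand of $\widehat{\cV}_L$ has a nonzero morphism to $\cO_x$, so every simple object occurs in $\cO_x$. Since $k+1\geq2$, no simple object has class proportional to $\delta$.
\end{proof}

\begin{definition}
A heart in $\cD_Z$ is \emph{$Z$-standard} if it has the form $\Phi(\cH_L^{Z'})$, where $X'$ is a model over $Y$ and $\Phi$ is a composition of equivalences $\Psi_{L'}$ between models over $Y$.
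\end{definition}

\begin{lemma}\label{lem:closed}
\begin{enumerate}
\item[(a)] For each simple object $S$ of $\cH_L^Z$, there is $L'\in\Mut$ such that $\cH_{L'}^Z=\cH_L^Z$ and $S$ is simple in $\cH_{L'}(X)$.
\item[(b)] Any simple tilt of a $Z$-standard heart is $Z$-standard.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \Cref{lem:local}, the conditions that $\theta_\xi$ vanishes on $S$ and is positive on the other simple objects of $\cH_L^Z$ define a nonempty open subset of a hyperplane in $W$. Choose $\xi_0$ in this subset, lying on at most one hyperplane of the arrangement. Choose $L'$ whose alcove contains points $\xi$ arbitrarily close to $\xi_0$ with $\theta_\xi(S)>0$. For such $\xi$ close to $\xi_0$, the function $\theta_\xi$ is positive on both $\cH_L^Z$ and $\cH_{L'}^Z$. So these hearts are equal by \Cref{lem:unique}.

Now $\theta_{\xi_0}$ is non-negative on $\cH_{L'}(X)$ and vanishes on at most one simple object. So all composition factors of $S$ in $\cH_{L'}(X)$ are isomorphic. Since $\End(S)=\mathbb{C}$, the object $S$ is simple there.

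(b) It suffices to treat a simple object $S$ of $\cH_L^Z$. Choose $\omega\in W$ with $\omega\cdot[S]>0$. After applying $\Psi_L$, we may assume by \Cref{lem:over} that $\omega$ is non-negative on the curves in $Z$. Then $S$ is not a shifted sheaf, so it is a sheaf. By (a), we may also assume that $S=S_i$ is simple in $\cH_L(X)$. \Cref{prop:bundle}~(b) gives $\mu_S\cH_L^Z\subseteq\cH^Z_{\nu_iL}$, and so equality holds.
\end{proof}

An infinite sequence of tilts determines a divisor class, as follows.

\begin{lemma}\label{lem:escape}
Let $\cB$ be a heart in $\cD_Z$. For $r\geq0$, let $\cH_r=\cF_r[1]*\cT_r$ be $Z$-standard tilts of $\cB$, with $\cF_0\subsetneq\cF_1\subsetneq\cdots$. Then there is $\omega\in W$, nonzero on some curve in $Z$, such that
$$\omega\cdot[A]\leq0\ \text{ for }A\in\bigcap_r\cT_r,\qquad\omega\cdot[A]\geq0\ \text{ for }A\in\cF_0.$$
\end{lemma}

\begin{proof}
Choose $\xi_r\in W$ such that $\theta_{\xi_r}$ is positive on $\cH_r$. This is an open condition, and it only involves the degrees of $\xi_r$ on the curves in $Z$. So we may assume that $\xi_r$ lies in an alcove and has degrees in $[0,1]$ on the other curves.

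Suppose that $\xi_r$ and $\xi_s$ both lie in the alcove of $L$. Write $\cH_r=\Phi(\cH_{L'}^{Z'})$. Then $\theta_{\xi_r}$ is positive on $\cH_{L'}^{Z'}$ and on $\cH_L^{Z'}$, so these hearts are equal by \Cref{lem:unique}. Hence $\theta_{\xi_s}$ is positive on $\cH_r$, and \Cref{lem:unique} gives $\cH_r=\cH_s$. Thus $r=s$.

A bounded set meets only finitely many alcoves, so $\|\xi_r\|\to\infty$. Let $\omega$ be a limit point of $\xi_r/\|\xi_r\|$. It is nonzero and vanishes on the curves not in $Z$. The inequalities follow from $\theta_{\xi_r}\geq0$ on $\cT_r$ and $\theta_{\xi_r}\leq0$ on $\cF_r\supseteq\cF_0$.
\end{proof}

\section{Shortening extended hearts along the fibre}\label{sec:short}

For a point $x\in C$, we write $\tp_x$ and $\dep_x$ for the functions attached to the heart $\cG_{\{x\}}$. They can be computed using $\cO_x$ alone. \Cref{lem:corner} applies to the completed stalk of an object $E\in\cD$ at $x$, with $\Gamma=\widehat{\cO}_{X,x}$. In particular, $\tp_xE$ is the largest $j$ with $H^j(E)_x\neq0$. We put
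$$\tp E=\max_{x\in C}\tp_xE\quad\text{and}\quad\dep E=\min_{x\in C}\dep_xE.$$
For $E\neq0$, these are integers, and $\tp E\geq\dep E-1$.

A nonempty connected closed subset $Z\subseteq C$ is a point or a connected union of curves. If $Z$ is a point, we declare $\cG_Z$ to be the only $Z$-standard heart, and we write $\cH_L^Z=\cG_Z$.

\begin{definition}
An integer $t$ is \emph{isolated along $Z$} for $E\in\cD$ if $\tp_xE<t$ for a general point $x$ of every curve that meets $Z$ without lying in $Z$.
\end{definition}

By \Cref{lem:over}~(c), this condition is preserved by the equivalences between models over $Y$.

\begin{lemma}\label{lem:isolated}
Let $E\in\cD$ have support meeting $Z$, and let $t$ be isolated along $Z$ for $E$. Let $\cL$ be a $Z$-standard heart with $\tp_\cL E\leq t$, and put $b=\dep_\cL E$.
\begin{enumerate}
\item[(a)] We have $b\leq t+1$. There is $M\in\cL$ with $\Hom(E,A[-t])\cong\Hom(M,A)$ functorially in $A\in\cL$.
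\item[(b)] Let $S\in\cL$ be simple, and let $E\to S[-t]$ and $S[-b]\to E$ be nonzero morphisms. Then $b\leq t$, and the composition $E\to S[-t]\to E[b-t]$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\cL=\cH_L^Z$. Let $P$ be the complex $P(E)$ of \Cref{lem:local}, or the completed stalk if $Z$ is a point. Then $P\neq0$, its cohomology vanishes in degrees above $t$, and $M=H^t(P)$ has finite length. In (b), we have $M\neq0$. So both assertions follow from \Cref{lem:corner}.
\end{proof}

We can now prove the reduction theorem.

\begin{theorem}\label{thm:reduce}
Let $0\neq E\in\cD$ satisfy $\Hom(E,E[j])=0$ for $j<0$. Then there are a flop equivalence $\Phi\colon\cD\to\cD(X')$, a nonempty connected closed subset $Z$ of the exceptional fibre of $X'$, a heart $\cL=\cH_L^Z$ and an integer $t$, such that $E'=\Phi(E)$ has the following properties.
\begin{enumerate}
\item[(i)] The integer $t$ is isolated along $Z$ for $E'$.
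\item[(ii)] $\tp_\cL E'=\dep_\cL E'=t$.
\item[(iii)] There is a simple object $S\in\cL$ and a nonzero composition $E'\to S[-t]\to E'$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that no such data exist. For an image $E'$ of $E$ under a flop equivalence, let $c(E')$ be the number of curves in the support of its highest cohomology sheaf. Consider the images with $\dep E'\geq\dep E$. For these, $\tp E'$ is bounded below, so we can choose one for which $(\tp E',c(E'))$ is lexicographically minimal. We rename it $E$ and its model $X$. Put $t=\tp E$, and let $Z$ be a connected component of the support of $H^t(E)$. Then $t$ is isolated along $Z$.

The following holds.
\begin{enumerate}
\item[($\star$)] Let $\cL$ be a $Z$-standard heart with $\tp_\cL E\leq t$ and $\dep_\cL E=b$. If $S\in\cL$ is simple and $\Hom(S[-b],E)\neq0$, then $\Hom(E,S[-t])=0$.
\end{enumerate}
Indeed, otherwise \Cref{lem:isolated}~(b) gives $b\leq t$ and a nonzero morphism $E\to E[b-t]$ factoring through $S[-t]$. The hypothesis on $E$ forces $b=t$. Then (i)--(iii) hold on a model realizing $\cL$, contrary to our assumption.

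If $Z=\{x\}$, then ($\star$) fails for $S=\cO_x$. So $Z$ is a union of curves, and we let $X\to Y$ be its contraction.

\smallskip
\emph{Step 1: an alternative.} Let $\cB$ be a heart in $\cD_Z$ with $\dep_\cB E\geq b$, and let $M\in\cB$ represent the functor $\Hom(E,(-)[-t])$ on $\cB$. Let $\cH_0=\cF_0[1]*\cT_0$ be a $Z$-standard tilt of $\cB$ with $\tp_{\cH_0}E\leq t$. We claim that one of the following holds.
\begin{enumerate}
\item[(A)] There is a $Z$-standard heart $\cL$ with $\tp_\cL E\leq t$ and $\dep_\cL E\geq b+1$.
\item[(B)] There is $\omega\in W$, nonzero on some curve in $Z$, such that $\omega\cdot[Q]\leq0$ for every quotient $Q$ of $M$ in $\cB$, and $\omega\cdot[A]\geq0$ for every $A\in\cF_0$.
\end{enumerate}
Assume that (A) fails. Let $\cH_r=\cF_r[1]*\cT_r$ be a $Z$-standard tilt of $\cB$ with $\tp_{\cH_r}E\leq t$. Then $\dep_{\cH_r}E=b$, by \Cref{lem:step} and the failure of (A). As $\cH_r$ is a length heart, it has a simple object $S$ with $\Hom(S[-b],E)\neq0$. By ($\star$), \Cref{lem:step} and \Cref{lem:closed}~(b), the heart $\cH_{r+1}=\mu_S\cH_r$ has the same properties as $\cH_r$, and $\cF_r\subsetneq\cF_{r+1}$.

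We thus obtain an infinite sequence of tilts. Since $\cF_r[1]\subseteq\cH_r$ and $\tp_{\cH_r}E\leq t$, we have $\Hom(E,\cF_r[-t])=0$. So $M$ and all its quotients belong to every $\cT_r$, and (B) follows from \Cref{lem:escape}.

\smallskip
\emph{Step 2: passing from sheaves to a length heart gains one degree.} Let $\beta$ be the lowest degree in which the support of the cohomology of $E$ meets $Z$. By \Cref{lem:corner}~(a),
\begin{equation}\label{eq:dep}
\dep E\leq\beta+1.
\end{equation}
We apply Step 1 with $\cB=\cG_Z$ and $b=\beta$. Here $M$ is the direct summand of $H^t(E)$ supported on $Z$.

To find $\cH_0$, take an ample line bundle $\mathcal{N}'$ such that $M\otimes\mathcal{N}'$ is globally generated. Since $H^1(X,\cO_X)=0$ and $H^2(X,-)=0$, we have $\chi(Q\otimes\mathcal{N}')>0$ for every nonzero quotient sheaf $Q$ of $M$. Choose $\xi$ in an alcove such that $-\xi-\mathcal{N}'$ is nef. Then $\theta_\xi(Q)>0$ for all these $Q$. Let $\cH_0=\cH_L^Z$ be the heart belonging to this alcove. As $\theta_\xi$ is negative on nonzero objects of $\cF_0$, we get $M\in\cT_0$. Together with $\tp_{\cG_Z}E=t$, this gives $\tp_{\cH_0}E\leq t$.

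Let $C_i$ be a curve in $Z$. It lies in the support of $M$, so some line bundle on $C_i$ is a quotient of $M$. On the other hand, $\cO_{C_i}(-m)\in\cF_0$ for large $m$, as it admits no nonzero morphism from $\cV_L$. So (B) would force $\omega\cdot C_i=0$ for all curves in $Z$, which is excluded. Hence (A) holds with $b=\beta$.

\smallskip
\emph{Step 3: returning to sheaves removes a curve.} Among the $Z$-standard hearts $\cB$ with $\tp_\cB E\leq t$, choose one for which $b=\dep_\cB E$ is maximal. This is possible by Step 2 and \Cref{lem:isolated}~(a), and $b\geq\beta+1$. Let $M\in\cB$ be as in \Cref{lem:isolated}~(a), and apply Step 1 with $\cH_0=\cB$. By maximality, (A) fails. So we obtain $\omega$ as in (B).

Transport $\cB$ to a heart $\cH_L^{Z_1}$ on a model over $Y$, and then apply $\Psi_L$ to pass to a model given by \Cref{lem:over}~(b). We get a model $X'$ over $Y$ and a flop equivalence $\Phi\colon\cD\to\cD(X')$, composed of equivalences between models over $Y$, such that $\Phi(\cB)=\cH_L^{Z'}$ and $\omega$ is non-negative on the curves in $Z'$. The curves in $Z$ and those in $Z'$ span the same subgroup of $N_1$, because $\Phi(\cD_Z)=\cD_{Z'}$. So $\omega\cdot C'>0$ for some curve $C'\subseteq Z'$. Put $E'=\Phi(E)$ and $M'=\Phi(M)$.

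For $x\notin Z'$, the numbers $\tp_xE'$ and $\dep_xE'$ equal those of $E$, by \Cref{lem:over}~(c). For $x\in Z'$, we have $\cO_x\in\cH_L^{Z'}$, so
$$\tp_xE'\leq t\quad\text{and}\quad\dep_xE'\geq b\geq\beta+1.$$
By \eqref{eq:dep}, it follows that $\dep E'\geq\dep E$ and $\tp E'\leq t$.

The sheaf $H^0(M')$ is a quotient of $M'$ in the tilt $\cH_L^{Z'}$ of $\cG_{Z'}$. So $\omega\cdot[H^0(M')]\leq0$. Since $\omega$ is non-negative on the curves in $Z'$, the curve $C'$ is not in the support of $H^0(M')$. Hence, for general $x\in C'$,
$$\Hom(E',\cO_x[-t])\cong\Hom(M',\cO_x)\cong\Hom(H^0(M'),\cO_x)=0.$$
Thus $C'$ is not in the support of $H^t(E')$. But $Z$ and $Z'$ have the same number of curves, and every curve in $Z$ is in the support of $H^t(E)$. So either $\tp E'<t$, or $\tp E'=t$ and $c(E')<c(E)$. This contradicts the choice of $E$.
\end{proof}

\section{Brick complexes, length hearts and stability conditions}\label{sec:class}

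\begin{theorem}\label{thm:brick}
An object $E\in\cD$ is a brick complex if and only if a shift of $E$ is a simple object of a standard heart, or is the image under a flop equivalence of a skyscraper sheaf on a model.
\end{theorem}

\begin{proof}
The listed objects are brick complexes. Conversely, apply \Cref{thm:reduce} to a brick complex $E$. The composition in (iii) is an isomorphism, so $E'\cong S[-t]$. If $Z$ is a point, then $S$ is a skyscraper sheaf. Otherwise, $S$ is a simple object of some $\cH_{L'}(X')$, by \Cref{lem:closed}~(a).
\end{proof}

In particular, when $X$ is smooth, every spherical object of $\cD$ is a shift of a simple object of a standard heart, since skyscraper sheaves are not spherical.

\begin{theorem}\label{thm:heart}
Every length heart $\cA$ in $\cD$ is a shift of a standard heart.
\end{theorem}

\begin{proof}
Since $K_0(\cD)$ has finite rank, $\cA$ has finitely many simple objects. Let $E$ be their direct sum, and let $(\cA^{\leq0},\cA^{\geq0})$ be the $t$-structure of $\cA$. For any $A\in\cD$, we have
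\begin{equation}\label{eq:aisle}
\begin{aligned}
A\in\cA^{\leq0}&\iff\Hom(A[j],E)=0\text{ for all }j>0,\\
A\in\cA^{\geq0}&\iff\Hom(E,A[j])=0\text{ for all }j<0.
\end{aligned}
\end{equation}
Apply \Cref{thm:reduce} to $E$. After a flop equivalence and a shift, we may assume that its conclusions hold for $E$ itself, with $t=0$. Then (ii) and \eqref{eq:aisle} give $\cL\subseteq\cA$. If $Z=C$, then $\cL$ is a standard heart of $\cD$, and $\cA=\cL$.

Suppose that $Z\neq C$. Since $C$ is connected, there is a curve $C_i$ not contained in $Z$ and a point $p\in C_i\cap Z$. As $\cO_p\in\cL$, we have $\dep_pE\geq0$. By \Cref{lem:corner}~(a), the stalk of $E$ at $p$ has no cohomology in degrees below $-1$. Together with (i), this shows that the stalk at a general point $x\in C_i$ has cohomology only in degree $-1$. For general $x$, this cohomology has no nonzero submodule of finite length. Therefore $\tp_xE\leq-1$ and $\dep_xE\geq0$. By \eqref{eq:aisle}, the nonzero object $\cO_x$ lies in both $\cA^{\geq1}$ and $\cA^{\leq0}$, which is impossible.
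\end{proof}

Together with \Cref{rmk:connected}, this proves the second theorem of the introduction.

We refer to \cite{B2} for locally finite stability conditions and for the topology of $\Stab\cD$. To avoid a clash of notation, we denote central charges by $\zeta$. The group $\mathbb{R}$ acts continuously on $\Stab\cD$ by rotation of phases. For a length heart $\cH$, the set $U(\cH)$ of stability conditions with heart $\cH$ is a product of semi-closed upper half-planes, one for each simple object \cite[Lemma~5.2]{B3}. In particular, it is connected.

\begin{theorem}\label{thm:stab}
Every locally finite stability condition on $\cD$ has a rotation whose heart is standard. The space $\Stab\cD$ is connected.
\end{theorem}

\begin{proof}
Let $S$ be a simple object of a standard heart. Its class $(\chi(S),[S])$ is primitive, and the function $\xi\mapsto\theta_\xi(S)$ vanishes on a wall $\xi\cdot\alpha=m$ with $\alpha\in\Delta$. So $\alpha$ is an integer multiple of $[S]$, which leaves finitely many possibilities for $[S]$. By \Cref{thm:brick}, the classes of all brick complexes therefore lie in finitely many cosets of $\mathbb{Z}\delta$.

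Let $(\zeta,\cP)$ be a locally finite stability condition. Its stable objects are brick complexes, and they have only countably many phases. Choose $\phi\in\mathbb{R}$ that is not one of these phases, and put $\vartheta=\operatorname{Im}(e^{-i\pi\phi}\zeta)$. The values of $\vartheta$ on stable objects are nonzero and lie in finitely many cosets of $\mathbb{Z}\vartheta(\delta)$. So their absolute values are bounded below by some $\varepsilon>0$.

Every object of the heart $\cP(\phi,\phi+1]$ has a finite filtration by stable objects of that heart. Hence $\vartheta\geq\varepsilon$ on its nonzero objects, and it is a length heart. By \Cref{thm:heart}, it is a shift of a standard heart. This proves the first assertion.

By \Cref{rmk:connected}, it remains to show that $U(\cH)$ and $U(\cH')$ lie in the same component whenever $\cH$ and $\cH'$ are standard and $\cH'$ is a tilt of $\cH$. Choose $\theta$ positive on $\cH$ and $\theta'$ positive on $\cH'$. The central charge $\zeta=-\theta'+i\theta$ defines a point $(\zeta,\cP)$ of $U(\cH)$. The heart $\cP(\frac12,\frac32]$ is a tilt of $\cH$ on which $\theta'$ is non-negative. By \Cref{lem:unique}, it equals $\cH'$. So a rotation of $(\zeta,\cP)$ lies in $U(\cH')$.
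\end{proof}

One might expect from \cite{HaW,S} that every heart in $\cD$ is a tilt of a length heart. This is false as soon as $C$ is reducible.

\begin{example}\label{ex:drift}
Let $n\geq2$, and let $\cB$ be the tilt of $\cG(X)$ at the torsion class $\cG_{C_1}$. Suppose that $\cB$ is a tilt of a length heart $\cA$, and let $\ell\colon K_0(\cD)\to\mathbb{Z}$ be the length function of $\cA$. If $Q$ is a quotient of $B$ in $\cB$, then $H^0_\cA(Q)$ is a quotient of $H^0_\cA(B)$. So $\ell(Q)\leq\ell(H^0_\cA(B))$.

For each $m\geq1$, the object $\cO_{C_1}\in\cB$ has a quotient of class $m\delta$. The object $\cO_{C_2}[1]\in\cB$ has a quotient of class $-m\delta$, supported at a point of $C_2\setminus C_1$. Hence $\ell(\delta)=0$. But by \Cref{thm:heart}, the heart $\cA$ contains an object of class $\delta$ or $-\delta$. So $\cB$ is not a tilt of any length heart.
\end{example}

\appendix

\section{Mutation of tilting bundles}\label{sec:app}

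In this appendix, we prove \Cref{prop:bundle}. For an irreducible fibre, these tilting bundles were constructed by Donovan and Wemyss \cite{DW}. We fix a model and denote it by $X$. Since $f$ is small, $f_*$ is a fully faithful functor from vector bundles to reflexive $R$-modules, and it commutes with duality. Since the fibres of $f$ have dimension at most one, $\Ext^2(\cV,-)$ vanishes on coherent sheaves for any vector bundle $\cV$.

\begin{proof}[Proof of \Cref{prop:bundle}]
Suppose that $L\in\Mut$ is the direct image of a tilting bundle $\cV=\cV_0\oplus\cdots\oplus\cV_n$. Then $\RHom(\cV,-)$ identifies $\cH=\cH_L(X)$ with $\fl\End_R(L)$. It sends sheaves to complexes with cohomology in degrees $0$ and $1$, so $\cG(X)\subseteq\cH*\cH[-1]$. Hence $\cH$ is a tilt of $\cG(X)$, and it clearly contains each $\cO_x$. The functions $\chi(\cV_i,-)$ count composition factors in $\cH$, and they are positive multiples of the functions $\theta_\xi$ at the vertices of the alcove. This proves (a) for $L$.

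By \Cref{thm:known}~(a) and (c), it now suffices to construct a tilting bundle for each $\nu_iL$, and to verify (b). Put $\cW=\cV/\cV_i$. Let $u\colon\cU\to\cV_i$ be a minimal right $\add\cW$-approximation, and $v\colon\cV_i\to\cU'$ a minimal left one. Regard $A\in\cH$ as a module. The kernel of $\Hom(u,A)$ is the largest submodule of $A$ in $\Filt S_i$, and the cokernel of $\Hom(v,A)$ is its largest quotient in $\Filt S_i$. Thus
\begin{equation}\label{eq:approx}
\begin{aligned}
\Hom(u,A)\text{ is injective}&\iff\Hom(S_i,A)=0,\\
\Hom(v,A)\text{ is surjective}&\iff\Hom(A,S_i)=0.
\end{aligned}
\end{equation}

Suppose first that $S_i$ is a shifted sheaf. Then $\Hom(S_i,\cO_x)=0$ for all points $x$, so $u$ is surjective by \eqref{eq:approx}. Its kernel $\cK$ is a vector bundle, and $f_*(\cW\oplus\cK)=\nu_iL$. The approximation property gives $\Ext^1(\cW,\cK)=0$. The spaces $\Ext^1(\cK,\cW)$ and $\Ext^1(\cK,\cK)$ are quotients of $\Ext^1(\cU,\cW)$ and $\Ext^1(\cU,\cK)$, so they vanish. Since $\cV_i$ is the cokernel of $\cK\to\cU$, the bundle $\cW\oplus\cK$ generates. Hence it is tilting.

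Suppose next that $S_i$ is a sheaf. A nonzero morphism $\cO_x\to S_i$ would be injective as a morphism of sheaves and surjective in $\cH$, and hence an isomorphism. This is impossible, because all $n+1$ simple objects occur in $\cO_x$. So by \eqref{eq:approx}, the morphism $v$ is injective on every fibre, and its cokernel $\cK'$ is a vector bundle. Its dual $v^\vee$ is a surjective right approximation for the tilting bundle $\cV^\vee$. By the argument of the previous paragraph, $\cW\oplus\cK'$ is tilting. Its direct image is $(\nu_i(L^*))^*\cong\nu_iL$.

It remains to prove (b) in this second case. For $A\in\cH$, the complex $\RHom(\cK',A)$ is given by the map $\Hom(v,A)$, placed in degrees $0$ and $1$. So $\cH_{\nu_iL}(X)$ contains $S_i[1]$, and by \eqref{eq:approx} it contains every $A\in\cH$ with $\Hom(A,S_i)=0$. Therefore it contains the heart $\mu_{S_i}\cH$, and the two are equal.
\end{proof}

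\end{document}
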